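# The sharp strong height gap theorem for semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belolipetsky and Hurtado proved that a set generating a Zariski dense subgroup of a congruence lattice $\Gamma\subset\mathrm{PGL}_2(\mathbb R)^a\times\mathrm{PGL}_2(\mathbb C)^b$ has normalized height $\gg\log\operatorname{covol}(\Gamma)/d^2$, where $d$ is the degree of the field of definition. We prove this for all irreducible congruence lattices in all adjoint semisimple groups, real or $S$-adic. We show that $d^2$ is optimal, which answers their question negatively. For maximal lattices, $d^2$ can be replaced by $d$ once the discriminant factor is removed from the covolume. The main tool is an effective strong approximation theorem, uniform in the number field.

## 1. Introduction

### Setting

Let $k$ be a number field of degree $d$ and absolute discriminant $\Delta_k$. For a finite place $v$, let $O_v$, $\varpi_v$, $\mathbb F_v$, $q_v$ be the valuation ring of $k_v$, a uniformizer, the residue field and its order.

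Let $\mathbf G$ be an absolutely simple adjoint $k$-group of dimension $n$, with Lie algebra $\mathfrak g$ and simply connected cover $\pi:\tilde{\mathbf G}\to\mathbf G$. Traces, eigenvalues and heights refer to the embedding $\mathbf G\subset\mathrm{SL}(\mathfrak g)$. As in [BH], for a finite set $F\subset\mathbf G(k)$ put
$$\hat h(F)=\lim_{m\to\infty}\frac1m\max_{A\in F^m}h(A),\qquad h(A)=\frac1d\sum_v d_v\log^+\|A\|_v ,$$
where $d_v$ is the local degree. Breuillard's definition [Br1] takes the maximum separately at each place. Our results hold for both definitions.

Call $F$ **full** if $\langle F\rangle$ is Zariski dense in $\mathbf G$ and its traces generate $k$.

Fix a finite product $G=\prod_i\mathbf G_i(E_i)$ with a Haar measure. Here the $E_i$ are local fields of characteristic zero, and the $\mathbf G_i$ are absolutely simple, adjoint and isotropic. Call $G$ **real** if all the $E_i$ are archimedean.

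Suppose that the pairs $(E_i,\mathbf G_i)$ are the pairs $(k_v,\mathbf G_{k_v})$ for $v$ in a set $S_0$, and that $\mathbf G(k_v)$ is compact at the other archimedean places. Let $S$ consist of $S_0$ and all archimedean places. An (irreducible) **arithmetic lattice** is a subgroup $\Gamma\subset G$ commensurable with the $S$-integral points of such a $\mathbf G$. It lies in $\mathbf G(k)$ [BP, Prop. 1.2]. It is a **congruence lattice** if it contains $\pi(\tilde{\mathbf G}(k)\cap K')$ for some compact open subgroup $K'\subset\tilde{\mathbf G}(\mathbb A^S)$. Maximal arithmetic lattices are congruence lattices.

For real $G$, a set $F\subset\Gamma$ is full exactly when $\langle F\rangle$ is Zariski dense in $G$ over $\mathbb R$ (Lemma 6.1).

### Previous results

Breuillard [Br1] proved the height gap $\hat h(F)\ge c(n)>0$ for sets generating non-virtually-solvable groups. Chen, Hurtado and Lee [CHL] gave a second proof. Frączyk, Hurtado and Raimbault [FHR] deduced a Margulis lemma with radius proportional to $d$.

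For $G=\mathrm{PGL}_2(\mathbb R)^a\times\mathrm{PGL}_2(\mathbb C)^b$, Belolipetsky and Hurtado [BH, Theorem 1.1] obtained inequality (a) below. Their argument treats maximal lattices and their principal congruence subgroups. They left open the extension to other real and $S$-adic groups. They also asked whether $d^2$ can be replaced by $d$ [BH, Question 1.7]. I know of no later solution of either problem.

### New results

**Theorem A.** *For every $G$ as above there is $c=c(G)>0$ with the following property. Let $\Gamma\subset G$ be an arithmetic lattice, and let $F\subset\Gamma$ be finite and full.*

*(a) If $\Gamma$ is any congruence lattice, then*
$$\hat h(F)\ge c\max\Big(1,\ \frac{\log\operatorname{covol}(\Gamma)}{d^2}\Big).$$

*(b) If $\Gamma$ is a maximal lattice, or a principal congruence subgroup of one, then also*
$$\hat h(F)\ge \frac cd\,\log\frac{\operatorname{covol}(\Gamma)}{\Delta_k^{n/2}}.$$

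Part (b) is new even for $\mathrm{PGL}_2$. For these lattices it gives the inequality asked for in [BH] whenever the root discriminant $\Delta_k^{1/d}$ is bounded. In general that inequality is false.

**Theorem B.** *Let $\mathbf G_0$ be an absolutely simple adjoint isotropic $\mathbb R$-group, and let $G=\mathbf G_0(\mathbb R)^a\times\mathbf G_0(\mathbb C)^b$ with $a+b\ge1$. There is $C=C(G)$ with the following property. For every integer $d\ge\max(2,a+2b)$ and every real $t\ge C$, there are a maximal arithmetic lattice $\Gamma\subset G$ over a field of degree $d$, a finite full set $F\subset\Gamma$, and a point $o$ of the symmetric space such that*
$$\hat h(F)\le Ct,\qquad \log\operatorname{covol}(\Gamma)\ge d^2t/C,\qquad \max_{\gamma\in F}\operatorname{dist}(o,\gamma o)\le Cdt .$$

Thus Theorem A(a) is optimal up to the constant for every simple real $G$, and for every group considered in [BH].

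The main ingredient of Theorem A is the following theorem. Let $F\subset\mathbf G(k)$ be finite and full, and put $\Lambda=\langle F\rangle$. Let $S$ be any finite set of places containing the archimedean ones, let $O$ be the ring of $S$-integers, and suppose that $\Lambda$ preserves an $O$-lattice $L\subset\mathfrak g$. For $v\notin S$ put
$$U_v=\mathbf G(k_v)\cap \mathrm{GL}(L_v),\qquad K_v=\pi^{-1}(U_v)\subset\tilde{\mathbf G}(k_v),\qquad K=\prod_{v\notin S}K_v .$$
Let $H$ be the closure in $K$ of $\tilde\Lambda=\{g\in\tilde{\mathbf G}(k):\pi(g)\in\Lambda\}$.

**Theorem C.** *There is a constant $C$, depending only on $n$, such that:*

1. *$\log\Delta_k\le Cd^2\hat h(F)$.*
2. *There is a finite set $B$ of places with $\sum_{v\in B}\log q_v\le Cd\,\hat h(F)$ such that, for $v\notin S\cup B$, the group $K_v$ is hyperspecial and is the only parahoric subgroup normalized by $\Lambda$.*
3. *$\log[K:H]\le Cd^2\hat h(F)$.*

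Finiteness of $[K:H]$ is the strong approximation theorem of Weisfeiler [We]; see also Pink [Pi]. Over $\mathbb Q$, Breuillard [Br2, Theorem 2.3] bounded the primes at which reduction fails to be surjective. Part (3) bounds the whole index, uniformly in $k$. Part (1) is essentially Silverman's discriminant inequality [Si] applied to traces.

**Corollary D (strong Margulis lemma).** *For real $G$ there is $\varepsilon>0$ with the following property. Let $\Gamma$ be a congruence lattice of covolume $V$, and let $x$ be a point of the symmetric space. Then the elements $\gamma\in\Gamma$ with*
$$\operatorname{dist}(x,\gamma x)\le\varepsilon\Big(d+\frac{\log^+V}{d}\Big)$$
*do not generate a Zariski dense subgroup of $G$. In particular this holds with radius $\varepsilon\sqrt{\log^+V}$. For maximal $\Gamma$ it also holds with radius $\varepsilon\log^+(V/\Delta_k^{n/2})$.*

Theorem B, with $t$ fixed and $d\to\infty$, shows that the square root cannot be improved.

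The plan of combining short generic words, a discriminant estimate and a volume formula comes from [BH]. Section 3 follows the outline of [We, Pi]. The main new work is the control of the bad places in Section 4 and the construction in Section 7.

## 2. Short words and traces

In Sections 2–5 we use the notation of Theorem C, and implied constants depend only on $n$.

Let $z$ be the order of $\ker\pi$, and put $\Lambda'=\pi(\tilde\Lambda)$. This is a normal subgroup of $\Lambda$, and $\Lambda/\Lambda'$ embeds in $H^1(k,\ker\pi)$. So $\Lambda'$ contains all commutators and all $z$-th powers of elements of $\Lambda$.

Writing $h$ also for the absolute Weil height, define
$$\eta=\sup\{h(\alpha)/m:\ m\ge1,\ \alpha\text{ an eigenvalue of an element of }F^m\}.$$
If $\alpha$ is an eigenvalue of $\gamma$, then $jh(\alpha)\le h(\gamma^j)$ for all $j\ge 1$. Hence $\eta\le\hat h(F)$. By [Br1, Corollary 1.7], some product of boundedly many elements of $F$ has an eigenvalue of height $\gg1$. Thus
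$$1\ll\eta\le\hat h(F).\tag{2.1}$$
We prove Theorems A and C with $\eta$ in place of $\hat h(F)$.

Call an element *short* if it lies in $F^m$ with $0\le m\ll1$. Call a number *small* if its height is $\ll\eta$. By (2.1), a fixed integer polynomial in traces of short elements is small. It also lies in $O$.

Let $W$ be a representation of $\mathbf G$. The spans of $F^0\cup\dots\cup F^m$ in $\operatorname{End}W$ increase strictly until they stabilize. The limit is a finite-dimensional algebra containing $F$, hence also $F^{-1}$. So if $\dim W\ll1$, the span of $\Lambda$ has a basis of short elements.

Taking $W=(k\oplus\mathfrak g)^{\otimes e}$ shows that a polynomial of bounded degree $e$ which is nonzero on $\mathbf G$ is nonzero at a short element. This is a simple form of escape from subvarieties [EMO]. It also applies on $\mathbf G\times\mathbf G$, one variable at a time.

We now choose four small nonzero elements of $O$. The constants $D$ and $p_0$ below depend only on $n$ and are fixed in Section 3.

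**The number $\delta$.** By Burnside's theorem, $\operatorname{End}\mathfrak g$ has a basis of short elements $\gamma_1=1,\gamma_2,\dots,\gamma_{n^2}$. Put $\delta=\det(\operatorname{tr}\gamma_i\gamma_j)\neq0$. For $v\notin S$ and any $\Lambda$-stable lattice $M\subset\mathfrak g_v$, Cramer's rule gives
$$\delta\operatorname{End}(M)\subset\textstyle\sum_iO_v\gamma_i.\tag{2.2}$$

**The number $\tau$.** Consider the Capelli polynomial
$$c(x;y)=\sum_{s\in \mathrm{Sym}(n^2)}\operatorname{sgn}(s)\,y_0x_{s(1)}y_1\cdots x_{s(n^2)}y_{n^2}.$$
Take the $x_i$ to be all the matrix units. One can choose matrix units $y_i$ so that only $s=1$ contributes and the value is $e_{11}$. By multilinearity, some value $c_0$ with all arguments among the $\gamma_i$ has $\tau=\operatorname{tr}c_0\ne0$.

**The number $\phi$.** By Jordan's theorem there is $J=J(n)$ such that $[x^J,y^J]=1$ holds in every finite subgroup of $\mathrm{GL}_n$ in characteristic zero. The function $\operatorname{tr}[x^{zJ},y^{zJ}]-n$ is not identically zero on $\mathbf G\times\mathbf G$. Indeed, in a compact form the power maps are onto, and only the identity has trace $n$. Choose short $x_0,y_0$ with
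$$\phi=\operatorname{tr}[x_0^{zJ},y_0^{zJ}]-n\neq0.$$

**The number $\psi$.** Let $g_1,\dots,g_r$ be short elements forming a basis of the span of $\Lambda$ in $\operatorname{End}\big((k\oplus\mathfrak g)^{\otimes D}\big)$. This algebra is semisimple, so its trace form is nondegenerate:
$$\psi=\det\big((1+\operatorname{tr}g_ig_j)^D\big)\ne0.$$
Note that $r$ is the dimension of the space of functions on $\mathbf G$ given by polynomials of degree $\le D$.

Put $\beta=p_0!\,\delta^2\tau\phi\psi$, and let $B$ be the set of places outside $S$ dividing $\beta$. The number $\beta$ does not depend on $L$, and
$$\sum_{v\in B}\log q_v\le\log|O/\beta O|\le d\,h(\beta)\ll d\eta.\tag{2.3}$$

Let $R\subset O$ be the ring generated by the numbers $n\operatorname{tr}\gamma$, $\gamma\in\Lambda$.

**Lemma 2.1.** *There is a nonzero ideal $\mathfrak f$ of the ring of integers $O_k$, contained both in $R$ and in the different of $k$, with $\log \mathrm N\mathfrak f\ll d^2\eta$. In particular $\log\Delta_k\ll d^2\eta$.*

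*Proof.* Let $k'$ be the field generated by the traces $\operatorname{tr}(s\gamma_i\gamma_j)$ with $s\in F\cup\{1\}$. By Cramer's rule, left multiplication by $s\in F$ maps $\sum k'\gamma_i$ into itself, hence onto itself. So this space contains $\Lambda$, and $k'=k$. We therefore have a tower
$$\mathbb Q=k_0\subsetneq k_1\subsetneq\dots\subsetneq k_l=k,\qquad k_i=k_{i-1}(\theta_i),$$
with each $\theta_i\in R$ small.

Consider one step $E'=E(\theta)$, of degree $m$ and with relative different $\mathfrak D$. Write
$$\prod_{\theta'\ne\theta}\frac{X-\theta'}{\theta-\theta'}=\sum_{j<m}b_jX^j\in E'[X],$$
where $\theta'$ runs over the other conjugates of $\theta$ over $E$. Lagrange interpolation gives $y=\sum_j\operatorname{Tr}_{E'/E}(yb_j)\theta^j$ for all $y\in E'$.

Let $\mathfrak b\subset O_{E'}$ be the common denominator ideal of the $b_j$, and let $\mathfrak c$ be the denominator ideal of $\theta$. Then
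$$\mathfrak b\mathfrak D^{-1}\subset\sum_{j<m}O_E\theta^j\subset\mathfrak c^{1-m}.$$
Hence $\mathfrak e=\mathfrak b\mathfrak c^{m-1}$ lies in $O_E[\theta]\cap\mathfrak D$. By the ultrametric inequality,
$$\frac{\log \mathrm N\mathfrak e}{[E':\mathbb Q]}\le\sum_{\theta'\neq\theta}\big(h(\theta')+h(\theta-\theta')\big)+(m-1)h(\theta)\ll(m-1)\eta .$$

Let $\mathfrak e_i$ be this ideal for the $i$-th step, of degree $m_i$, and put $\mathfrak f_i=\mathfrak e_1\cdots\mathfrak e_i\subset O_{k_i}$, with $\mathfrak f_0=\mathbb Z$. Inductively, $\mathfrak f_i\subset\mathfrak f_{i-1}O_{k_{i-1}}[\theta_i]\subset R$. Differents multiply in towers, and $\sum(m_i-1)\le d-1$. So $\mathfrak f=\mathfrak f_l$ has the required properties. ∎

**Lemma 2.2.** *Let $T_p$ be a set of places outside $S$ lying over one prime $p$. Let $\mathcal B$ be the $\mathbb Z_p$-span of $\Lambda$ in $\prod_{v\in T_p}\operatorname{End}\mathfrak g_v$. For any $\Lambda$-stable lattices $M_v\subset\mathfrak g_v$,*
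$$\mathcal B\supset\prod_{v\in T_p}\mathfrak f\,\delta^2\tau\operatorname{End}(M_v).$$

*Proof.* Let $I$ be the additive group generated by the values of $c$ with arguments in $\Lambda$. It is a two-sided ideal of the ring $\mathbb Z[\Lambda]\subset\operatorname{End}\mathfrak g$.

The polynomial $c$ is alternating in $n^2$ variables, and left multiplication by $\gamma$ on $\operatorname{End}\mathfrak g$ has trace $n\operatorname{tr}\gamma$. This gives Razmyslov's identity
$$\sum_ic(x_1,\dots,\gamma x_i,\dots,x_{n^2};y)=n\operatorname{tr}(\gamma)\,c(x;y).$$
So $I$ is an $R$-module, and $\mathfrak f\gamma_ic_0\gamma_j\subset\mathbb Z[\Lambda]$ for all $i,j$.

The ideal $\mathfrak f$ is dense in $\prod_{T_p}\mathfrak fO_v$. By (2.2), $\mathcal B$ therefore contains $\prod_{T_p}\mathfrak f\delta^2I_v$, where $I_v$ is the two-sided ideal of $\operatorname{End}(M_v)$ generated by $c_0$. This ideal contains the matrix entries of $c_0$ as scalars, hence contains $\tau$. ∎

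## 3. The good places

We use the following consequence of Bruhat–Tits theory ([Se, Prop. 8], [La, Lemma 2.4]). Every compact subgroup of $\mathbf G(k_v)$ lies in $\mathcal G'(O_E)$, for some finite extension $E/k_v$ and some adjoint semisimple $O_E$-model $\mathcal G'$ of $\mathbf G_E$.

**Lemma 3.1.** *Let $v\notin S\cup B$.*

1. *Every compact subgroup of $\mathbf G(k_v)$ containing $\Lambda$ lies in $U_v$.*
2. *The schematic closure $\mathcal G_v$ of $\mathbf G$ in $\mathrm{GL}(L_v)$ is adjoint semisimple, and its Lie algebra is homothetic to $L_v$. The group $K_v=\tilde{\mathcal G}_v(O_v)$ is hyperspecial.*
3. *$K_v$ is the only parahoric subgroup normalized by $\Lambda$.*

*Proof.* By (2.2), $\Lambda$ spans $\operatorname{End}(L_v)$ over $O_v$. So $\Lambda$ is irreducible on $L_v/\varpi_vL_v$, and every $\Lambda$-stable lattice is homothetic to $L_v$. The same holds after finite extension of scalars. This gives (1).

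Choose $E$ and $\mathcal G'$ as above with $U_v\subset\mathcal G'(O_E)$. Then $\operatorname{Lie}\mathcal G'$ is homothetic to $L_v\otimes O_E$. The adjoint representation of $\mathcal G'$ is a closed immersion, and schematic closure commutes with flat base change. Hence $\mathcal G_v\otimes O_E=\mathcal G'$, and $\mathcal G_v$ is adjoint semisimple by descent. Its Lie algebra is a $\Lambda$-stable lattice. The simply connected cover $\tilde{\mathcal G}_v\to\mathcal G_v$ is finite, so $K_v=\tilde{\mathcal G}_v(O_v)$. This gives (2).

Let $P$ be a parahoric subgroup normalized by $\Lambda$. Its normalizer in $\mathbf G(k_v)$ is compact, so $P\subset K_v$ by (1). Thus $P$ corresponds to a parabolic subgroup of $\mathcal G_v\otimes\mathbb F_v$, whose Lie algebra is $\Lambda$-stable. Irreducibility forces $P=K_v$. ∎

Lemma 2.1, Lemma 3.1 and (2.3) prove parts (1) and (2) of Theorem C.

For part (3) we need three known facts. They hold in characteristic $p>p_0$, for suitable $p_0=p_0(n)$ and $D=D(n)$. Let $\mathbf H$ be an absolutely simple adjoint group of dimension $n$ over $\mathbb F_q$, and let $\Sigma(\mathbf H)$ be the image of $\tilde{\mathbf H}(\mathbb F_q)$ in $\mathbf H(\mathbb F_q)$.

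**(F1)** (Chevalley, Steinberg; see [GLS, §§2.2, 2.5].) The group $\tilde{\mathbf H}(\mathbb F_q)$ is perfect. The group $\Sigma(\mathbf H)$ is nonabelian simple, equals the derived group of $\mathbf H(\mathbb F_q)$, and has trivial centralizer there. Its order is divisible by $q$ and is $\asymp q^n$. Every isomorphism $\Sigma(\mathbf H)\to\Sigma(\mathbf H')$ is induced by an isomorphism of the ground fields and an isomorphism of algebraic groups.

**(F2)** (Vasiu [Va, Theorem 1.3].) Let $\tilde{\mathcal H}$ be a simply connected semisimple group over the Witt ring $W(\mathbb F_q)$. No proper closed subgroup of $\tilde{\mathcal H}(W(\mathbb F_q))$ maps onto $\tilde{\mathcal H}(\mathbb F_q)$.

**(F3)** (Larsen–Pink [LP, Theorems 0.5 and 0.6].) Let $Q\subset\mathbf H(\overline{\mathbb F}_p)$ be a finite subgroup. Suppose that every polynomial of degree $\le D$ in the adjoint matrix entries that vanishes on $Q$ vanishes on $\mathbf H$. Then $\mathbf H_{\overline{\mathbb F}_p}$ has a model $\mathbf H_0$ over a finite field $\mathbb F_{q_0}$ with $\Sigma(\mathbf H_0)\subset Q\subset\mathbf H_0(\mathbb F_{q_0})$.

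The hypothesis in [LP] is that $Q$ and $\mathbf H$ have the same invariant subspaces in a certain fixed representation of the Chevalley group scheme. We take $D$ to bound the degrees of its matrix coefficients.

Let $T_0$ be the set of places outside $S$ dividing $\beta\mathfrak f$. Call $v$ *good* if $v\notin S\cup T_0$. A good place is unramified over $\mathbb Q$ and has residue characteristic $p>p_0$. For good $v$ put $\Sigma_v=\Sigma(\mathcal G_v\otimes\mathbb F_v)$. By (F1) and (F2),
$$\text{no proper closed subgroup of }K_v\text{ maps onto }\Sigma_v.\tag{3.1}$$
Since $\mathfrak f\subset R$, the ring $R$ maps onto $\mathbb F_v\times\mathbb F_w$ for distinct good places $v,w$.

**Lemma 3.2.** *$H$ projects onto $K^*=\prod_{v\ \mathrm{good}}K_v$.*

*Proof.* *One place.* Let $Q$ be the image of $\Lambda$ in $\mathcal G_v(\mathbb F_v)$. By flatness, the functions of degree $\le D$ on the special fibre form a space of dimension at most $r$. Since $\psi$ is a unit at $v$, the $r$ functions $g\mapsto(1+\operatorname{tr}g_ig)^D$ are linearly independent on $Q$. So (F3) applies.

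The traces of $Q$ lie in $\mathbb F_{q_0}$ and generate $\mathbb F_v$, so $q_0\ge q_v$. Also $\Sigma(\mathbf H_0)\subset[Q,Q]\subset\Sigma_v$. By (F1) the index of $\Sigma(\mathbf H_0)$ in $\Sigma_v$ is bounded in terms of $n$, and we take $p_0$ larger than this bound. A simple group of order divisible by $p$ has no proper subgroup of index less than $p$. Hence $[Q,Q]=\Sigma_v$, and $\Lambda'$ maps onto $\Sigma_v$.

*Two places.* Suppose that $\Lambda'$ does not map onto $\Sigma_v\times\Sigma_w$. By Goursat's lemma, its image is the graph of an isomorphism $\alpha$. By (F1), $\alpha$ extends to an isomorphism $\mathcal G_v(\mathbb F_v)\to\mathcal G_w(\mathbb F_w)$ with $\operatorname{tr}\alpha(g)=s(\operatorname{tr}g)$, for some field isomorphism $s:\mathbb F_v\to\mathbb F_w$.

Each $\gamma\in\Lambda$ normalizes the graph. So $\alpha(\gamma_v)^{-1}\gamma_w$ centralizes $\Sigma_w$ and is trivial. The image of $R$ in $\mathbb F_v\times\mathbb F_w$ then lies in the graph of $s$, a contradiction.

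*All places.* A subgroup of a finite product of nonabelian simple groups that maps onto every pair of factors is the whole product. So $H$ maps onto $\prod\Sigma_v$. By (3.1), the kernel of $K_v\to\Sigma_v$ lies in the Frattini subgroup of $K_v$, hence in that of $K^*$. The lemma follows. ∎

For a set $T$ of places, write $K_T$ and $U_T$ for the products over $T$, and $H_T$ for the projection of $H$ to $K_T$.

**Lemma 3.3.** *There is a finite set $T$ of places outside $S$ with $\sum_{v\in T}\log q_v\ll d^2\eta$ and $[K:H]=[K_T:H_T]$.*

*Proof.* By Lemma 3.2, $H^*=H\cap K^*$ is normal in $K^*$, and $K^*/H^*$ is a quotient of $H/H^*=H_{T_0}$. Let $T_1$ be the set of good $v$ for which $H^*$ has trivial image in $\Sigma_v$.

At any other good place, $H^*$ projects onto $K_v$ by (3.1). It then contains $[H^*,K_v]=[K_v,K_v]$, which is dense in $K_v$, again by (3.1). So $[K:H]=[K_T:H_T]$ for $T=T_0\cup T_1$.

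The group $\prod_{T_1}\Sigma_v$ is a quotient of $H_{T_0}$. The kernel of $H_{T_0}\to\prod_{T_0}\mathrm{GL}(L_v/\varpi_vL_v)$ is normal and prosolvable, so it has trivial image in this quotient. Therefore
$$\prod_{T_1}q_v\le\prod_{T_1}|\Sigma_v|\le\prod_{T_0}q_v^{n^2}.$$
Now apply (2.3) and Lemma 2.1. ∎

## 4. The bad places

Fix a prime $p$ and put $j=j_p=1+\lceil\log(dn^2)/\log p\rceil$. Normalize valuations by $\operatorname{ord}p=1$. The order of a matrix is the least order of its entries. Put $\omega(g)=\operatorname{ord}(g-1)$.

If $\mathcal A$ is a $\mathbb Z_p$-algebra that is free of rank at most $dn^2$, and $g\in\mathcal A^\times$, then
$$g^{mp^j}\in1+p^2\mathcal A\quad\text{for some }m\ge1\text{ prime to }p.\tag{4.1}$$
Indeed, choose $m$ so that $g^m$ has $p$-power order in $\mathcal A/p\mathcal A$. Then $g^m-1$ is nilpotent there, and $p^{j-1}\ge dn^2$ gives $g^{mp^{j-1}}\in1+p\mathcal A$. Raising to the power $p$ gives (4.1).

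The next lemma produces an element that is close to the identity, but not too close.

**Lemma 4.1.** *Let $v\mid p$, let $A\subset\mathrm{GL}_n(O_v)$ be a subgroup, and let $x,y\in A$ satisfy $w=[x^J,y^J]\ne1$. Then some $g\in A$ satisfies $2\le\omega(g)\le\omega(w)+4nj$.*

*Proof.* Let $A_2=\{g\in A:\omega(g)\ge2\}$. The group $Q=A/A_2$ is finite, and $A_2\ne1$ by Jordan's theorem. Let $\mu$ be the minimum of $\omega$ on $A_2$, and put $b=n(j+1)\le2nj$. If $\mu\le2b$ we are done, so assume $\mu>2b$. Choose a section $s:Q\to A$.

*Claim: if $Q'\subset Q$ is a subgroup with $\operatorname{ord}|Q'|\le b$, there is a homomorphism $\rho:Q'\to\mathrm{GL}_n(O_v)$ with $\operatorname{ord}(\rho-s)\ge\mu-b$ on $Q'$.*

This is the usual averaging argument for almost representations (compare [Ka]). Write $s(a)s(a')=(1+\kappa(a,a'))s(aa')$, so that $\operatorname{ord}\kappa\ge\mu$. Associativity gives
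$$\kappa(a,a')+\kappa(aa',a'')\equiv s(a)\kappa(a',a'')s(a)^{-1}+\kappa(a,a'a'')$$
up to terms of order $\ge2\mu$. Put $e(a)=|Q'|^{-1}\sum_{a''\in Q'}\kappa(a,a'')$, which has order $\ge\mu-b$. Averaging over $a''$ gives
$$\kappa(a,a')\equiv e(a)+s(a)e(a')s(a)^{-1}-e(aa')$$
up to terms of order $\ge2\mu-b$. Hence $a\mapsto(1-e(a))s(a)$ is multiplicative up to terms of order $\ge\mu'=2\mu-2b$. Since $\mu'-2b=2(\mu-2b)>0$, iterating this correction converges. This proves the claim.

Such a $\rho$ is injective, because $\mu-b\ge2$.

Suppose that $p^b$ divides $|Q|$, and take a subgroup $Q'$ of order $p^b$. It embeds in $\mathrm{GL}_n(\bar k_v)$, and its exponent divides $p^j$ by (4.1). Representations of finite $p$-groups over $\bar k_v$ are monomial, so $Q'$ has a diagonalizable subgroup of index dividing $n!$. Thus $\operatorname{ord}|Q'|\le nj+\operatorname{ord}(n!)<b$, a contradiction.

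So the claim applies to $Q$ itself. By Jordan's theorem, $[\rho(xA_2)^J,\rho(yA_2)^J]=1$. Hence $\omega(w)\ge\mu-b$, which proves the lemma. ∎

**Proposition 4.2.** *Let $T_p$ be a set of places over $p$ and outside $S$. The closure $Y_p$ of $\Lambda'$ in $U_{T_p}$ contains*
$$\prod_{v\in T_p}\big\{g\in U_v:\ g-1\in\beta\mathfrak f\,p^{5nj}\operatorname{End}(L_v)\big\}.$$

*Proof.* Let $\mathcal B$ be as in Lemma 2.2. It is free of rank at most $dn^2$ over $\mathbb Z_p$. Put $Y'=Y_p\cap(1+p^2\mathcal B)$.

For $g\in Y'$, the element $\log g\in p^2\mathcal B$ is a derivation. So $\log g=\operatorname{ad}X_g$ for a unique $X_g\in\prod_{T_p}\mathfrak g_v$. Let $\mathfrak m$ be the $\mathbb Z_p$-span of the $X_g$. It is finitely generated, since $\operatorname{ad}\mathfrak m\subset p^2\mathcal B$.

The group $\Lambda$ normalizes $Y'$, and $X_{\gamma g\gamma^{-1}}=\gamma X_g$. So $\mathfrak m$ is a $\mathcal B$-module. This gives the key inclusion
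$$[\mathfrak m,\mathfrak m]=(\operatorname{ad}\mathfrak m)\,\mathfrak m\subset p^2\mathcal B\,\mathfrak m=p^2\mathfrak m .$$
Thus $\mathfrak m$ is a powerful Lie algebra. By [DDMS, Theorem 9.8], the Campbell–Hausdorff formula makes $\mathfrak m$ a pro-$p$ group, topologically generated by any $\mathbb Z_p$-basis. The $X_g$ span $\mathfrak m$, so they contain a basis. Since $Y'$ is a closed group,
$$Y'=\exp(\operatorname{ad}\mathfrak m).\tag{4.2}$$

Fix $v\in T_p$. Apply Lemma 4.1 to $\Lambda'\subset\mathrm{GL}(L_v)$, with $x=x_0^z$ and $y=y_0^z$. Since $\omega(w)\le\operatorname{ord}_v\phi$, we obtain $g\in\Lambda'$ with
$$2\le\omega_v(g)\le\operatorname{ord}_v\phi+4nj.$$
By (4.1), some power $g^{mp^j}$ with $p\nmid m$ lies in $Y'$. The corresponding $X\in\mathfrak m$ has $v$-component satisfying $\operatorname{ad}X_v=mp^j\log g$. Hence
$$\operatorname{ord}(\operatorname{ad}X_v)=\omega_v(g)+j\le\operatorname{ord}_v\phi+5nj .$$

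The lattice $M_v=\{Z\in\mathfrak g_v:\operatorname{ad}Z\in\operatorname{End}(L_v)\}$ is $\Lambda$-stable. The last inequality says that $\operatorname{End}(M_v)X_v\supset\phi p^{5nj}M_v$. By Lemma 2.2, $\mathfrak m$ therefore contains $\beta\mathfrak fp^{5nj}M_v$, placed in the $v$-component.

This holds for every $v\in T_p$. The logarithm of any element in the statement thus lies in $\operatorname{ad}\mathfrak m$, and (4.2) finishes the proof. ∎

## 5. Proof of Theorem C(3)

Take $T$ from Lemma 3.3, and let $T_p$ be the set of its places over $p$. The group $Y=\pi(H_T)$ is the closure of $\Lambda'$ in $U_T$, and
$$[K:H]=[K_T:H_T]\le z^{|T|}[U_T:Y].$$

We first separate the primes. Let $U^1=\prod_pU^1_p$ be the kernel of $U_T\to\prod_T\mathrm{GL}(L_v/\varpi_vL_v)$. Its index is at most $\Pi=\prod_Tq_v^{n^2}$. Each $U^1_p\subset U_{T_p}$ is a pro-$p$ group, so $Y\cap U^1$ is the product of its projections $Y^1_p$.

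The index $[Y_p\cap U_p^1:Y_p^1]$ is a power of $p$. It divides $[Y_p:Y^1_p]$, which divides $[Y:Y\cap U^1]\le\Pi$. So the product of these indices over all $p$ is at most $\Pi$. Consequently
$$[U_T:Y]\le\Pi\prod_p[U_p^1:Y_p^1]\le\Pi^2\prod_p[U_{T_p}:Y_p].$$

Both $|T|$ and $\log\Pi$ are $\ll d^2\eta$. Proposition 4.2, (2.3) and Lemma 2.1 now give
$$\log[K:H]\ll d^2\eta+\sum_p\sum_{v\in T_p}d_v\,j_p\log p .$$

If $p\ge dn^2$, then $j_p=2$. There are $\ll d/\log(dn^2)$ smaller primes by Chebyshev's estimate. Each of them satisfies $j_p\log p\le2\log p+\log(dn^2)$ and $\sum_{v\mid p}d_v=d$. So the double sum is at most
$$2\sum_{v\in T}e_v\log q_v+O(d^2),$$
where $e_v$ is the ramification index over $\mathbb Q$. The different has exponent at least $e_v-1$ at $v$, so
$$\sum_{v\in T}e_v\log q_v\le\sum_{v\in T}\log q_v+\log\Delta_k\ll d^2\eta.$$
Since $\eta\gg1$, this proves Theorem C. ∎

## 6. Proofs of Theorem A and Corollary D

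From now on constants may depend on $G$.

### The volume estimate

Let $P=\prod_{v\notin S}P_v$ be an open subgroup of $\tilde{\mathbf G}(\mathbb A^S)$, with each $P_v$ parahoric and with $P_v$ hyperspecial for $v\notin B$. Prasad's formula [Pr, Theorem 3.7] gives the covolume of $\tilde{\mathbf G}(k)\cap P$, for a canonical Haar measure, as
$$\Delta_k^{n/2}\,(\mathrm N\mathfrak d_{\ell/k})^{s/2}\,c_1^{\,d}\prod_{v\text{ finite}}\epsilon_v .$$
The Tamagawa number is $1$ and has been omitted. The other terms have the following properties.

- The constant $c_1$ depends only on the root system, and $s$ is bounded in terms of $n$.
- The extension $\ell/k$ has degree at most $3$ and is unramified outside $S\cup B$. Its discriminant $\mathfrak d_{\ell/k}$ has exponent at most $2+3v(6)$ at $v$, by the standard bound for the different.
- One always has $\epsilon_v\le q_v^n$. For $v\notin S\cup B$ one has $\epsilon_v\le(1-q_v^{-2})^{-n}$.

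We have $\zeta_k(2)\le\zeta(2)^d$, and the $q_v$ for finite $v\in S$ are determined by $G$. The kernel and cokernel of $\pi$ on $\prod_{S_0}\tilde{\mathbf G}(k_v)$ are also finite and determined by $G$. Therefore
$$\log\operatorname{covol}\pi\big(\tilde{\mathbf G}(k)\cap P\big)\le\frac n2\log\Delta_k+C\Big(d+\sum_{v\in B}\log q_v\Big).\tag{6.1}$$

### Proof of Theorem A

Choose a $\Gamma$-stable $O$-lattice $L$. For $v\notin S$, the group $\Gamma$ is bounded in $\mathbf G(k_v)$. It fixes a point of the building, so it normalizes a parahoric subgroup $P_v\subset\tilde{\mathbf G}(k_v)$. Let $N_v$ be the normalizer of $P_v$ in $\mathbf G(k_v)$, a compact group.

For $v\notin S\cup B$, Lemma 3.1 gives $P_v=K_v$ and $N_v=U_v$. Change $L$ at the places of $B$ so that $L_v$ is $N_v$-stable there too. Parahoric subgroups of $\tilde{\mathbf G}(k_v)$ are self-normalizing, so
$$H\subset P=\prod_{v\notin S} P_v\subset K.$$
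Put $\Gamma_P=\pi(\tilde{\mathbf G}(k)\cap P)$. By (6.1), (2.1) and (2.3),
$$\log\operatorname{covol}(\Gamma_P)\le\tfrac n2\log\Delta_k+Cd\eta.\tag{6.2}$$

**(a)** Suppose that $\Gamma\supset\pi(\tilde{\mathbf G}(k)\cap K')$ with $K'$ compact open. Since $H\subset\tilde\Lambda K'$, we have
$$\tilde{\mathbf G}(k)\cap H\subset\tilde\Lambda\cdot(\tilde{\mathbf G}(k)\cap K').$$
So $\Gamma$ contains $\pi(\tilde{\mathbf G}(k)\cap H)$, which has index at most $[K:H]$ in $\Gamma_P$. By (6.2) and Theorem C, $\log\operatorname{covol}(\Gamma)\le Cd^2\eta$. Together with (2.1), this proves (a).

**(b)** The group $\mathbf G(k)\cap\prod N_v$ preserves $L$ and contains $\Gamma$, so it is a lattice. It also contains $\Gamma_P$. If $\Gamma$ is maximal, then $\Gamma\supset\Gamma_P$, and (6.2) gives (b).

Now let $\Gamma$ be a principal congruence subgroup of a maximal lattice $\Gamma_0$. That is, $\Gamma$ is the kernel of the action of $\Gamma_0$ on $L'/\mathfrak nL'$, for a $\Gamma_0$-stable lattice $L'$ and a nonzero ideal $\mathfrak n\subset O$. Since $\Lambda\subset\Gamma$, we have $\phi\in\mathfrak n$. Thus
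$$\log[\Gamma_0:\Gamma]\le n^2\log|O/\phi O|\ll d\eta,$$
and (b) for $\Gamma$ follows from (b) for $\Gamma_0$. ∎

### Real groups

Let $G$ be real, and let $\Omega$ be the set of embeddings $k\to\mathbb C$ inducing the places of $S_0$. The complexification of the real algebraic group $G$ is $\prod_{\sigma\in\Omega}{}^\sigma\mathbf G(\mathbb C)$.

**Lemma 6.1.** *A finite set $F\subset\mathbf G(k)$ is full if and only if $\Lambda=\langle F\rangle$ is Zariski dense in $G$ over $\mathbb R$.*

*Proof.* Let $\Lambda$ be Zariski dense in $G$, hence in $\mathbf G$. Suppose that its traces generate a proper subfield of $k$. Fix $\sigma\in\Omega$. Some embedding $\sigma'\neq\sigma$ agrees with $\sigma$ on all these traces.

If $\sigma'\in\Omega$, this is a nontrivial polynomial relation on the complexification of $G$, which is impossible. If $\sigma'\notin\Omega$, the traces of $\sigma(\Lambda)$ are bounded by $n$. As $\sigma(\Lambda)$ spans the matrix algebra, it is then bounded. Compact linear groups are real algebraic, so this contradicts density in a noncompact factor.

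Conversely, let $F$ be full. The Zariski closure of $\Lambda$ maps onto each simple group ${}^\sigma\mathbf G(\mathbb C)$. If it is proper, its projection to some pair of factors is the graph of an algebraic isomorphism. Such an isomorphism preserves adjoint traces. Two distinct embeddings would then agree on $k$, which is absurd. ∎

*Proof of Corollary D.* Let $F$ be the finite set of elements of $\Gamma$ moving $x$ by at most $\varrho$. Suppose that it generates a Zariski dense subgroup. Then $F$ is full.

An eigenvalue of an element of $F^m$ is an algebraic integer. It has modulus $1$ under embeddings extending some $\sigma\notin\Omega$. It has modulus at most $e^{Cm\varrho}$ under embeddings extending some $\sigma\in\Omega$. Since $|\Omega|$ depends only on $G$, we get $\eta\ll\varrho/d$.

Theorem A was proved with $\eta$ in place of $\hat h(F)$. So $\varrho\gg d+(\log^+V)/d\ge2\sqrt{\log^+V}$. For maximal $\Gamma$ we also get $\varrho\gg\log^+(V/\Delta_k^{n/2})$. ∎

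## 7. Proof of Theorem B

We twist a Cartan decomposition by a square root, as in Borel's construction of cocompact lattices [Bo1]. The field will be totally ramified at a large prime.

### Step 1: a rational Cartan decomposition

*The Lie algebra of $\mathbf G_0$ has a $\mathbb Q$-form $\mathfrak g_0=\mathfrak k\oplus\mathfrak p$, compatible with a Cartan involution $\vartheta$, such that $\mathfrak p$ has a basis $\xi_1,\dots,\xi_l$ with each $\operatorname{ad}\xi_i$ diagonalizable with integer eigenvalues.*

Let $\mathfrak s$ be the split form over $\mathbb Q$, with Chevalley generators $e_i,f_i,h_i$. Let $\mathfrak s^\pm$ be the eigenspaces of the Chevalley involution $e_i\mapsto-f_i$. Then $\mathfrak u=\mathfrak s^+\oplus\sqrt{-1}\,\mathfrak s^-$ is a $\mathbb Q$-form of the compact Lie algebra.

By the classification of real forms [Kn, Ch. VI], $\mathbf G_0$ corresponds to an involution $\vartheta\neq1$ of the form
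$$e_i\mapsto\epsilon_ie_{\nu(i)},\qquad f_i\mapsto\epsilon_if_{\nu(i)},$$
where $\nu$ is a diagram symmetry and $\epsilon_i=\pm1$. This involution preserves $\mathfrak u$. Write its eigenspace decomposition as $\mathfrak u=\mathfrak k\oplus\sqrt{-1}\,\mathfrak p$, and put $\mathfrak g_0=\mathfrak k\oplus\mathfrak p$.

If $\nu(i)\ne i$ for some $i$, take $\xi=h_i-h_{\nu(i)}$. Otherwise some $\epsilon_i=-1$, and we take $\xi=e_i+f_i$. In both cases $\xi\in\mathfrak p$, and $\operatorname{ad}\xi$ is diagonalizable with integer eigenvalues.

The rational points of the connected group with Lie algebra $\mathfrak k$ are Zariski dense in it, and $\mathfrak p_{\mathbb R}$ is an irreducible $\mathfrak k_{\mathbb R}$-module. So the conjugates of $\xi$ under these rational points span $\mathfrak p$. This proves the assertion.

Define cocharacters
$$\lambda_i(u)=u^{\operatorname{ad}\xi_i}=\sum_eu^eE_{i,e},$$
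where the $E_{i,e}$ are the spectral projections of $\operatorname{ad}\xi_i$. They satisfy $\vartheta\lambda_i(u)\vartheta=\lambda_i(u^{-1})$. Fix a basis of $\mathfrak g_0$, let $N_0$ be a common denominator of the entries of all the $E_{i,e}$, and put $N=10N_0^2$.

### Step 2: the field

Put $m=d-a-2b$. Let $(a',b')=(a-1,b)$ if $a\ge1$, and let $(a',b')=(0,b-1)$ if $a=0$. Choose a prime $p$ with $e^{dt}\le p\le2e^{dt}$. Taking $t$ large ensures that $p>C_1^d$ for any prescribed constant $C_1$. With $T_m$ the Chebyshev polynomial, define
$$g_0=\prod_{i=1}^{a'}(X-i)\prod_{i=1}^{b'}(X^2+i^2),\qquad g=g_0\cdot T_m(1+NX/2),\qquad f=X^d+p\,g .$$

The polynomial $g$ has integer coefficients of size at most $C^d$ and a positive leading coefficient $c_g$. Its degree is $d-1$ if $a\geq1$ and $d-2$ if $a=0$. Since $g(0)=g_0(0)$ is nonzero and bounded, $f$ is Eisenstein at $p$.

Let $x$ be a root of $f$ and put $k=\mathbb Q(x)$. Then $[k:\mathbb Q]=d$, the prime $p$ is totally ramified with uniformizer $x$, and
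$$\Delta_k\ge p^{d-1}.\tag{7.1}$$
All roots of $f$ have modulus at most $p^2$.

*Claim: $f$ has $m$ roots in $(-4/N,0)$, $a$ real roots outside $[-4/N,0]$, and $b$ pairs of nonreal roots.*

On $[-4/N,0]$ we have $|X^d|\le1\le|g_0|$. The factor $T_m(1+NX/2)$ takes the values $\pm1$ alternately at $m+1$ points of this interval. This gives $m$ roots of $f$ in its interior.

Consider the discs of radius $1/3$ around the roots of $g_0$. On them $|1+NX/2|\ge2$, so $|T_m(1+NX/2)|\ge1$. On their boundaries $|g_0|\gg1$ and $|X^d|\le C^d$. By Rouché's theorem each disc contains exactly one root of $f$. This root is real exactly when the centre is real.

If $a\ge1$, one root remains. It is real, and it is less than $-1$, because the sum of all roots is $-pc_g$ while the other roots contribute $O(d)$.

If $a=0$, two roots remain. The sum of the squares of all roots is $-2pc_g$, while the other roots contribute $O(d)$. So these two roots are not real. This proves the claim.

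### Step 3: the lattice and the set $F$

Define $u$ by $u+u^{-1}=2+Nx$, and put $y=u-u^{-1}$. Then $y^2=Nx(Nx+4)$ is a uniformizer above $p$, so $k(u)/k$ is quadratic. Let $\iota$ be its nontrivial automorphism. The fixed points of $\vartheta\otimes\iota$ in $\mathfrak g_0\otimes k(u)$ form the $k$-Lie algebra
$$\mathfrak g=(\mathfrak k\otimes k)\oplus(\mathfrak p\otimes ky).$$
Let $\mathbf G=\operatorname{Aut}(\mathfrak g)^\circ$. At the $m$ real places where $y^2<0$, this group is compact. At the other $a$ real places it is $\mathbf G_0$. So $\mathbf G$ defines arithmetic lattices in $G$.

Put $F=\{\lambda_1(u),\dots,\lambda_l(u)\}$. These elements commute with $\vartheta\otimes\iota$, so they lie in $\mathbf G(k)$.

The number $u$ is a unit and $(u-1)^2=Nxu$, so $u\equiv1\pmod{N_0}$. Hence the matrices
$$\lambda_i(u)^{\pm1}=1+\sum_e(u^{\pm e}-1)E_{i,e}$$
have algebraic integer entries. Thus $F$ lies in the stabilizer of the $O_k$-lattice $\mathfrak g\cap O_{k(u)}^n$. Let $\Gamma$ be a maximal lattice containing this stabilizer.

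We check that $F$ is full. The number $u$ has a conjugate off the unit circle, so it has infinite order. The Zariski closure of $\langle F\rangle$ therefore contains the images of all the $\lambda_i$. It equals $\mathbf G$, because $\mathfrak p$ generates $\mathfrak g_0$.

The eigenvalues $e$ of $\operatorname{ad}\xi_1$ are symmetric about $0$, and $u^e+u^{-e}-2\in e^2Nx+x^2\mathbb Z[x]$. So
$$\operatorname{tr}\lambda_1(u)-n\in\kappa Nx+x^2\mathbb Z[x],\qquad \kappa=\tfrac12\operatorname{tr}\big((\operatorname{ad}\xi_1)^2\big)>0 .$$
Since $p>\kappa N$, this number is a uniformizer at the totally ramified prime. It therefore generates $k$, and $F$ is full.

### Step 4: the estimates

**Height.** The unit $u$ has degree $2d$. At most $2(a+2b)$ of its conjugates lie off the unit circle, and all have modulus at most $Np^2+3$. So $h(u)\ll(\log p)/d\ll t$. The entries of the $\lambda_i(u)$ are fixed Laurent polynomials in $u$, and $\hat h$ does not depend on the basis. For either definition of the height,
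$$\hat h(F)\ll1+h(u)\ll t.$$

**Displacement.** Let $o$ be the base point determined by $\vartheta$ in the real factors and by $\mathfrak u$ in the complex factors. In the factor corresponding to $v$,
$$\lambda_i(u_v)=\lambda_i(|u_v|)\,\lambda_i(u_v/|u_v|),$$
and the second term fixes $o$. So $\operatorname{dist}(o,\lambda_i(u)o)\ll\log p\ll dt$.

**Covolume.** There are $c,C>0$ such that every arithmetic lattice in $G$ satisfies
$$\operatorname{covol}(\Gamma)\ge C^{-d}\Delta_k^{\,c}.$$
For types other than $A_1$ this is [Be, Prop. 3.3 and §4.1], which refines [BP]. For type $A_1$ it holds with $c=1/2$, by Borel's volume formula [Bo2] and the class number bound $h_k\le100(\pi/12)^d\Delta_k$ of [BP, §6].

By (7.1), for $d\ge2$ and $t$ large,
$$\log\operatorname{covol}(\Gamma)\ge c\,d(d-1)t-d\log C\gg d^2t .$$
This proves Theorem B. ∎
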